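\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DB}{\underline{\Omega}^{0}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On smoothable log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothable isolated log canonical singularity of
dimension at least three has a simply connected resolution. In
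particular, no cone over an Enriques surface is smoothable. More
generally, a projective manifold of dimension at least two with
numerically trivial canonical class has a smoothable cone only if it
is a simply connected Calabi--Yau manifold. We obtain a similar
restriction for Stanley--Reisner rings.
\end{abstract}

\sloppy

\maketitle

\section{Introduction}
\label{section:introduction}

All schemes below are defined over $\CC$. Smoothability is understood
as follows.

\begin{definition}
\label{definition:smoothing}
A \emph{singularity} $(X,x)$ of dimension $n$ is a reduced algebraic
scheme of pure dimension $n$ with a closed point, considered up to
passing to \'etale neighborhoods. A \emph{deformation} of $(X,x)$ is a
singularity $(\XX,x)$ of dimension $n+1$ with a flat morphism
$t:\XX\longrightarrow\mathbb{A}^{1}$ whose scheme fibre over $0$ is
$X$. It is a \emph{smoothing} if $\XX\setminus X$ is smooth.
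\end{definition}

No condition is imposed on the canonical class of $\XX$. For an
isolated singularity, smoothability in this sense is equivalent to
smoothability of the analytic germ (see \cite{Elkik}). By the
fundamental group of a resolution of $(X,x)$ we mean that of the
preimage of a small contractible neighborhood of $x$. It does not
depend on the resolution.

A log terminal singularity has a simply connected resolution. This was
proved by J.~Koll\'ar in dimension three and by S.~Takayama in general
(see \cite{Kollar-Shafarevich}, \cite{Takayama}). For log canonical
singularities the statement is false. Indeed, let $S$ be a connected
projective manifold, let $L$ be an ample line bundle on $S$, and put
$$
C(S,L):=\Spec\bigoplus_{m\geqslant 0}H^{0}(S,mL).
$$
The resolution of this cone has fundamental group $\pi_{1}(S)$, and
the cone is log canonical whenever $K_{S}\equiv 0$. Moreover, the
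fundamental group of every closed surface occurs for the resolution of
some isolated log canonical threefold singularity (see
\cite{Kollar-examples}).

In moduli theory one needs to know which of these singularities appear
on limits of smooth varieties. In dimension $\geqslant 3$, a
smoothable isolated log canonical singularity must be Cohen--Macaulay
and its link must have finite fundamental group. This follows from
\cite{Bhatt-de-Jong}, \cite{Kawakita} and \cite{Braun} (see
Lemma~\ref{lemma:finite} below, and \cite{Greuel-Steenbrink},
\cite{Kollar-Kovacs} for earlier restrictions of this kind). Thus
cones over abelian and bielliptic surfaces are not smoothable. For a
general primitively polarized $\mathrm{K3}$ surface of genus $g$, the
cone is smoothable exactly when $g\leqslant 10$ or $g=12$ (see
\cite{Coughlan-Sano}).

These results do not decide the case of Enriques surfaces, whose cones
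are rational singularities with finite local fundamental group.
Classically, a threefold with an Enriques hyperplane section is
singular (see \cite{Conte-Murre}), but this excludes only the
smoothings obtained by moving a hyperplane section of a larger cone.
The same question arises for free quotients of Calabi--Yau manifolds,
and for the examples of \cite{Kollar-examples} attached to the real
projective plane. We know of no earlier answer in these cases. All of
them are covered by the first assertion of our main theorem.

\begin{theorem}
\label{theorem:main}
Let $(X,x)$ be a smoothable singularity of dimension $n\geqslant 3$.
\begin{enumerate}
\item\label{case:lc} If $(X,x)$ is isolated and log canonical, then
its resolution is simply connected.
\item\label{case:cone} If $(X,x)$ is the vertex of a cone $C(S,L)$
such that $L-K_{S}$ is nef and big, then $\pi_{1}(S)$ has no
non-trivial finite quotients.
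\item\label{case:SR} Let $(X,x)$ be the vertex of $\Spec\CC[\Delta]$,
where $\CC[\Delta]$ is the Stanley--Reisner ring of a connected pure
simplicial complex $\Delta$. Then $\pi_{1}(\Delta)$ has no non-trivial
finite quotients. If $\Delta$ triangulates a closed manifold, then
this manifold is a simply connected rational homology sphere.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{corollary:CY}
Let $S$ be a connected projective manifold with $\dim S\geqslant 2$
and $K_{S}\equiv 0$. If $C(S,L)$ is smoothable for some ample $L$,
then $S$ is simply connected, $K_{S}\sim 0$, and $H^{i}(S,\OO_{S})=0$
for $0<i<\dim S$. In particular, if $\dim S=2$, then $S$ is a
$\mathrm{K3}$ surface.
\end{corollary}

For Enriques surfaces one can say more.

\begin{proposition}
\label{proposition:Enriques}
Let $S$ be an Enriques surface and $X=C(S,L)$. Then
\begin{itemize}
\item in every deformation of $X$, the nearby fibres have
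non-Gorenstein points;
\item the link of $X$, with its natural contact structure, is not
Stein fillable.
\end{itemize}
The second assertion holds for every $S$ of even positive dimension
such that $K_{S}\equiv 0$ and $\chi(\OO_{S})$ is odd.
\end{proposition}

To prove Theorem~\ref{theorem:main} we take a finite Galois cover of
$X$ which is \'etale over a modification of $X$, and extend it to the
total space of a smoothing. Each non-trivial deck transformation then
has an isolated fixed point, and two computations of its local
Lefschetz number are incompatible. The use of Riemann--Roch to compare
a resolution with a smoothing is due to J.~Wahl and E.~Looijenga (see
\cite{Wahl}, \cite{Looijenga}). For isolated singularities our
argument can be viewed as an equivariant form of their comparison.
Local Lefschetz numbers on singular varieties come from \cite{BFQ}. We
construct directly the version that we need.

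\begin{remark}
\label{remark:limits}
Theorem~\ref{theorem:main} fails for $n=2$, as the cone over a plane
cubic shows. In assertion (\ref{case:lc}) one cannot replace ``log
canonical'' by ``rational'', nor the resolution by the link (see
Remark~\ref{remark:examples}). Our conditions are only necessary. We
do not determine which simply connected Calabi--Yau manifolds have
smoothable cones. The manifold in assertion (\ref{case:SR}) is
homeomorphic to a sphere if its dimension is at most $4$, by the
Poincar\'e conjecture, but our method gives nothing about torsion in
its higher homology in larger dimensions.
\end{remark}

\section{Preliminaries}
\label{section:preliminaries}

For singularities of pairs and for semi log canonical singularities we
follow \cite{Kollar-Mori} and \cite{Kollar-book}. We write $\Lk(X)$
for the link of $(X,x)$, and $X^{\circ}$ for the punctured spectrum of
the henselian local ring of $X$ at $x$. For a finite group $G$,
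isomorphism classes of $G$-torsors on $X^{\circ}$ correspond to those
on $\Lk(X)$, by the comparison theorem
\cite[Expos\'e XVI, 4.1]{SGA4}.

\begin{lemma}
\label{lemma:extension}
Let $\XX$ be a smoothing of a singularity $(X,x)$ of dimension
$n\geqslant 3$ with connected link. Then $\Lk(\XX)$ is connected and
$\pi_{1}(\Lk(X))\simeq\pi_{1}(\Lk(\XX))$. In particular, every
$G$-torsor on $X^{\circ}$ extends to $\XX^{\circ}$.
\end{lemma}

\begin{proof}
The subspace $X\subset\XX$ is given by one equation, and its
complement is smooth of dimension $n+1$. Under these conditions the
local Lefschetz theorem says that the pair $(\Lk(\XX),\Lk(X))$ is
$(n-1)$-connected (see \cite{Hamm}, \cite{Hamm-Le}). Since
$n-1\geqslant 2$, the lemma follows.
\end{proof}

The next lemma is a combination of known results.

\begin{lemma}
\label{lemma:finite}
Let $(X,x)$ be a smoothable semi log canonical singularity of
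dimension $n\geqslant 3$ such that $X\setminus\{x\}$ is Gorenstein.
Then $X$ is Cohen--Macaulay and $\pi_{1}(\Lk(X))$ is finite.
\end{lemma}

\begin{proof}
Let $\XX$ be a smoothing. It is Gorenstein outside $x$ and has depth
$\geqslant 3$ at $x$. It is regular in codimension one, because $X$ is
a reduced Cartier divisor with smooth complement. Hence $\XX$ is
normal.

We use the theorem of B.~Bhatt and A.~J.~de~Jong
\cite{Bhatt-de-Jong}. Let $A$ be an excellent normal local
$\QQ$-algebra of dimension $\geqslant 4$, and let $t\neq 0$ be an
element of its maximal ideal such that $A/tA$ has depth $\geqslant 2$.
The theorem says that restriction from $A$ to $A/tA$ is injective on
the Picard groups of the punctured spectra. In our case the line
bundle $\omega_{\XX^{\circ}}$ restricts to the torsion line bundle
$\omega_{X^{\circ}}$. So it is torsion, and $K_{\XX}$ is
$\QQ$-Cartier.

By inversion of adjunction \cite{Kawakita}, the pair $(\XX,X)$ is log
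canonical. Since $X$ is Cartier and $\XX\setminus X$ is smooth, $\XX$
is log terminal. Hence $\XX$ and $X$ are Cohen--Macaulay (see
\cite[Theorem 5.22]{Kollar-Mori}). Finally, the link of a log terminal
singularity has finite fundamental group by \cite{Braun}. The link of
$X$ is connected, because $X$ has depth $\geqslant 2$ at $x$, and it
remains to apply Lemma~\ref{lemma:extension}.
\end{proof}

\begin{lemma}
\label{lemma:free}
Let $g\neq 1$ generate a finite group $H$ which acts freely on a
projective scheme $E$. Then for every $H$-equivariant coherent sheaf
$\FF$ on $E$ we have
$$
\sum_{i}(-1)^{i}\tr\left(g\mid H^{i}(E,\FF)\right)=0.
$$
\end{lemma}

\begin{proof}
Let $q:E\longrightarrow E/H$ be the quotient morphism. Then
$\FF=q^{*}\FF_{0}$ and
$q_{*}\FF=\bigoplus_{\psi}\FF_{0}\otimes M_{\psi}$, where $\psi$ runs
over the characters of $H$ and the $M_{\psi}$ are torsion line
bundles. The function $k\mapsto\chi(\FF_{0}\otimes M_{\psi}^{k})$ is a
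periodic polynomial, hence constant. So all characters have the same
multiplicity in $\sum(-1)^{i}H^{i}(E,\FF)$. This virtual
representation is therefore a multiple of the regular one.
\end{proof}

\begin{definition}
\label{definition:cover}
A \emph{free cover} of $(X,x)$ is a singularity $(X',x')$ with an
action of a finite group $G\neq\{1\}$ fixing $x'$ such that
\begin{itemize}
\item $(X,x)=(X',x')/G$, and $X'$ has depth $\geqslant 2$ at $x'$;
\item there is a $G$-equivariant projective morphism
$f:Y'\longrightarrow X'$, which is an isomorphism over
$X'\setminus\{x'\}$, such that $Y'$ is reduced and $G$ acts freely on
$Y'$.
\end{itemize}
In this case $X'^{\circ}\longrightarrow X^{\circ}$ is a $G$-torsor. We
say that the cover \emph{extends} to a deformation $\XX$ if this
torsor is the restriction of a $G$-torsor
$U\longrightarrow\XX^{\circ}$.
\end{definition}

For the rest of this section we fix a free cover which extends to a
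deformation $\XX$. Let $A$, $B=A/tA$ and $B'$ be the henselian local
rings of $\XX$, $X$ and $X'$. Put $A':=H^{0}(U,\OO_{U})$ and
$E':=f^{-1}(x')_{\mathrm{red}}$.

\begin{lemma}
\label{lemma:sequence}
The ring $A'$ is finite over $A$, and there is a $G$-equivariant exact
sequence of $A'$-modules
\begin{equation}
\label{equation:sequence}
0\longrightarrow A'\stackrel{t}{\longrightarrow}A'\longrightarrow
B'\longrightarrow T\longrightarrow 0,
\end{equation}
where $\dim_{\CC}T<\infty$ and $T^{G}=0$.
\end{lemma}

\begin{proof}
The ring $A$ is reduced, excellent and of pure dimension
$\geqslant 2$. So the sections of a locally free sheaf on
$\XX^{\circ}$ form a finite $A$-module, and this applies to $A'$. The
divisor $(t=0)$ on $U$ is $X'^{\circ}$, and
$H^{0}(X'^{\circ},\OO)=B'$ by the assumption on depth. Taking sections
of
$$
0\longrightarrow\OO_{U}\stackrel{t}{\longrightarrow}\OO_{U}
\longrightarrow\OO_{X'^{\circ}}\longrightarrow 0,
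$$
we get \eqref{equation:sequence} with $T$ supported at the closed
point. The subring $A\subseteq A'^{G}$ maps onto $B=B'^{G}$. Since
taking invariants is exact, $T^{G}=0$.
\end{proof}

Fix $g\in G\setminus\{1\}$ and put $H:=\langle g\rangle$. Let $\zeta$
be a primitive root of unity of order $|H|$. The group $H$ acts freely
on $U$. So the $\zeta$-eigensheaf of $g$ is a line bundle on $U/H$
whose local sections generate $\OO_{U}$. Since $U/H$ is quasi-affine,
there are $a_{1},\ldots,a_{N}\in A'$ without common zeros on $U$ such
that $g(a_{j})=\zeta a_{j}$.

Let $K_{\bullet}=\Lambda^{\bullet}\CC^{N}\otimes A'$ be the Koszul
complex of $a_{1},\ldots,a_{N}$. It is $H$-equivariant if $g$ acts on
$\CC^{N}$ as $\zeta$. For a finite $H$-equivariant $A'$-module $P$,
the homology of $K_{\bullet}\otimes P$ vanishes on $U$ and hence is
finite-dimensional. We set
\begin{equation}
\label{equation:lambda}
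\lambda_{g}(P):=\frac{1}{(1-\zeta)^{N}}\sum_{j}(-1)^{j}
\tr\left(g\mid H_{j}(K_{\bullet}\otimes P)\right).
\end{equation}
For an equivariant coherent sheaf on $X'$, we define $\lambda_{g}$ by
taking its henselian stalk at $x'$, which is an $A'$-module through
$A'\longrightarrow B'$.

\begin{lemma}
\label{lemma:lambda}
The function $\lambda_{g}$ has the following properties:
\begin{enumerate}
\item\label{item:additive} it is additive in equivariant exact
sequences;
\item\label{item:trace} $\lambda_{g}(P)=\tr(g\mid P)$ if
$\dim_{\CC}P<\infty$;
\item\label{item:vanishing}
$\sum_{i}(-1)^{i}\lambda_{g}(R^{i}f_{*}\FF)=0$ for every
$H$-equivariant coherent sheaf $\FF$ on $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (\ref{item:additive}) follows from the long exact sequence of
Koszul homology. If $P$ is finite-dimensional, the sum in
\eqref{equation:lambda} can be computed on the terms of the complex.
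It equals
$\sum_{j}\binom{N}{j}(-\zeta)^{j}\tr(g\mid P)
=(1-\zeta)^{N}\tr(g\mid P)$, which gives (\ref{item:trace}).

To prove (\ref{item:vanishing}), replace $Y'$ by its base change to
$\Spec B'$. Let $\mathcal{H}_{j}$ be the homology sheaves of
$K_{\bullet}\otimes\FF$. The two spectral sequences of
$K_{\bullet}\otimes R\Gamma(Y',\FF)=R\Gamma(Y',K_{\bullet}\otimes\FF)$
give
$$
(1-\zeta)^{N}\sum_{i}(-1)^{i}\lambda_{g}\left(H^{i}(Y',\FF)\right)=
\sum_{i,j}(-1)^{i+j}\tr\left(g\mid H^{i}(Y',\mathcal{H}_{j})\right).
$$
Each $\mathcal{H}_{j}$ is supported on $E'$, so it has a finite
filtration whose quotients are equivariant $\OO_{E'}$-modules. The
scheme $E'$ is projective and $H$ acts freely on it. By
Lemma~\ref{lemma:free}, the right hand side is zero.
\end{proof}

Recall that a reduced scheme $Z$ is \emph{Du Bois} if the natural map
$\OO_{Z}\longrightarrow\DB_{Z}$ to the zeroth graded piece of its
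filtered de Rham complex is a quasi-isomorphism (see \cite{Du-Bois}).
Smooth varieties are Du Bois. By \cite[Theorem 1.4]{Kollar-Kovacs}, so
are log canonical varieties, and so is every reduced union of log
canonical centers of a log canonical pair.

\begin{lemma}
\label{lemma:Du-Bois}
If $X'$ is Du Bois, then $\lambda_{g}(B')=1$.
\end{lemma}

\begin{proof}
Since $f$ is proper and is an isomorphism outside $x'$, there is an
exact triangle
\begin{equation}
\label{equation:triangle}
\DB_{X'}\longrightarrow Rf_{*}\DB_{Y'}\oplus\CC_{x'}\longrightarrow
Rf_{*}\DB_{E'}\stackrel{+1}{\longrightarrow}
\end{equation}
of bounded complexes with coherent cohomology (see \cite{Du-Bois}). It
is the Mayer--Vietoris triangle for the structure sheaf in the
$h$-topology (see \cite{Huber-Joerder}), and so it is functorial. Thus
its long exact cohomology sequence is $G$-equivariant, and so are the
spectral sequences
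$$
R^{p}f_{*}\mathcal{H}^{q}(\DB_{Z})\Longrightarrow
R^{p+q}f_{*}\DB_{Z},\qquad Z=Y',\ E'.
$$
The $\mathcal{H}^{q}(\DB_{Z})$ are equivariant coherent sheaves on
$Y'$. By Lemma~\ref{lemma:lambda} we get
$\sum_{i}(-1)^{i}\lambda_{g}(R^{i}f_{*}\DB_{Z})=0$ for both choices of
$Z$. Since $\DB_{X'}\simeq\OO_{X'}$, the triangle
\eqref{equation:triangle} now gives
$\lambda_{g}(B')=\lambda_{g}(\CC_{x'})=1$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}
\label{section:proof}

All three assertions will be deduced from the next statement.

\begin{proposition}
\label{proposition:key}
A Du Bois free cover of $(X,x)$ does not extend to any deformation of
$(X,x)$. In particular, a singularity of dimension $\geqslant 3$ which
has a Du Bois free cover is not smoothable.
\end{proposition}

\begin{proof}
Suppose that the cover extends, and keep the notation of
Section~\ref{section:preliminaries}. Applying
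Lemmas~\ref{lemma:lambda} and \ref{lemma:Du-Bois} to
\eqref{equation:sequence}, for every $g\neq 1$ we find
$$
\tr(g\mid T)=\lambda_{g}(B')-\lambda_{g}(A')+\lambda_{g}(A')=1.
$$
Therefore
$$
\dim T^{G}=\frac{1}{|G|}\sum_{g\in G}\tr(g\mid T)
=\frac{\dim T+|G|-1}{|G|}>0,
$$
contrary to Lemma~\ref{lemma:sequence}.

For the second assertion, note that $X=X'/G$ has depth $\geqslant 2$
at $x$, so its link is connected. By Lemma~\ref{lemma:extension}, the
cover would extend to any smoothing.
\end{proof}

It remains to produce such a cover in each case.

\begin{lemma}
\label{lemma:cover-lc}
Let $(X,x)$ be an isolated log canonical singularity of dimension
$\geqslant 2$. If the fundamental group of its resolution has a finite
quotient $G\neq\{1\}$, then $(X,x)$ has a Du Bois free cover.
\end{lemma}

\begin{proof}
Take a projective resolution $Y\longrightarrow X$ which is an
isomorphism outside $x$. Let $E$ be the fibre over $x$, and let $W$ be
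the preimage of a small conical neighborhood of $x$. Since $W$ is a
manifold and $E$ is a proper analytic subset, the map
$\pi_{1}(\Lk(X))=\pi_{1}(W\setminus E)\longrightarrow\pi_{1}(W)$ is
surjective. So $G$ defines a connected torsor on $\Lk(X)$.

After passing to an \'etale neighborhood of $x$, this torsor comes
from a finite morphism $X'\longrightarrow X=X'/G$ which is \'etale
outside $x$. Here $X'$ is normal and has one point over $x$. The
variety $X'$ is log canonical by
\cite[Proposition 5.20]{Kollar-Mori}, and hence Du Bois.

Let $Y'$ be the normalization of $Y$ in the function field of $X'$.
Over $W\setminus E$ it agrees with the unramified cover of $W$ defined
by $\pi_{1}(W)\longrightarrow G$. By normality the two agree over $W$.
Thus $Y'\longrightarrow Y$ is a $G$-torsor, and $G$ acts freely on
$Y'$.
\end{proof}

\begin{lemma}
\label{lemma:cover-cone}
Let $\dim S\geqslant 1$ and let $L-K_{S}$ be nef and big. If
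$\pi_{1}(S)$ has a finite quotient $G\neq\{1\}$, then $C(S,L)$ has a
Du Bois free cover.
\end{lemma}

\begin{proof}
Let $S'\longrightarrow S$ be the corresponding \'etale cover and let
$L'$ be the pullback of $L$. The cone $X':=C(S',L')$ is normal and
$X'/G=C(S,L)$. Let $Y'$ be the total space of the dual of $L'$, with
zero section $E'$. Then $G$ acts freely on $Y'$.

For $m\geqslant 1$ the divisor $mL'-K_{S'}$ is nef and big. By
Kawamata--Viehweg vanishing,
$$
H^{i}(Y',\OO_{Y'}(-E'))=\bigoplus_{m\geqslant 1}H^{i}(S',mL')=0
\qquad\text{for } i>0.
$$
So $Rf_{*}\OO_{Y'}(-E')$ is the ideal of the vertex. Since $Y'$ and
$E'$ are smooth, \eqref{equation:triangle} shows that $X'$ is Du Bois.
\end{proof}

For the standard properties of Stanley--Reisner rings used below, see
\cite[Chapter II]{Stanley}.

\begin{lemma}
\label{lemma:cover-SR}
Let $\Delta$ be a connected pure simplicial complex of dimension
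$\geqslant 1$. If $\pi_{1}(\Delta)$ has a finite quotient
$G\neq\{1\}$, then $\Spec\CC[\Delta]$ has a Du Bois free cover.
\end{lemma}

\begin{proof}
Let $\Delta'\longrightarrow\Delta$ be the corresponding connected
simplicial cover, and put $X':=\Spec\CC[\Delta']$. Send the variable
$z_{v}$ of a vertex $v\in\Delta$ to the sum of the variables of its
lifts. Two lifts of one vertex are never adjacent, and $G$ permutes
the lifts of each non-empty face simply transitively. So each
non-constant monomial goes to the sum of its lifts, and we obtain an
isomorphism $\CC[\Delta]\simeq\CC[\Delta']^{G}$.

The non-zero coordinates of a point of $\mathrm{Proj}\,\CC[\Delta']$
form a non-empty face. Hence $G$ acts freely on
$\mathrm{Proj}\,\CC[\Delta']$, and therefore on the blow up $Y'$ of
the vertex of $X'$. Since $\Delta'$ is connected and has positive
dimension, $X'$ has depth $\geqslant 2$ at the vertex. Finally, $X'$
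is a union of coordinate subspaces of an affine space. These are log
canonical centers of the sum of the coordinate hyperplanes, so $X'$ is
Du Bois.
\end{proof}

Now let $(X,x)$ be as in Theorem~\ref{theorem:main}. In case
(\ref{case:lc}), the fundamental group of the resolution is a quotient
of $\pi_{1}(\Lk(X))$, so it is finite by Lemma~\ref{lemma:finite}. By
Lemma~\ref{lemma:cover-lc} and Proposition~\ref{proposition:key} it is
trivial. Assertion (\ref{case:cone}) and the first part of
(\ref{case:SR}) follow from Proposition~\ref{proposition:key} and
Lemmas~\ref{lemma:cover-cone}, \ref{lemma:cover-SR}.

Suppose finally that $\Delta$ triangulates a closed manifold. We check
that Lemma~\ref{lemma:finite} applies to $X=\Spec\CC[\Delta]$. The
links of the non-empty faces have the homology of spheres of their own
dimension, so $X$ is Gorenstein outside the vertex. At the vertex it
has depth $\geqslant 2$. Each face of codimension one lies in exactly
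two facets, so $X$ is nodal in codimension one. The normalization of
$X$ with its conductor is a disjoint union of log canonical pairs
$(\mathbb{A}^{n},(z_{1}\cdots z_{n}=0))$. The forms
$$
\left(\frac{dz_{1}}{z_{1}}\wedge\ldots\wedge
\frac{dz_{n}}{z_{n}}\right)^{\otimes 2}
$$
have matching residues, and so they glue to a generator of
$\omega_{X}^{[2]}$. Thus $X$ is semi log canonical.

By Lemma~\ref{lemma:finite}, the group $\pi_{1}(\Lk(X))$ is finite and
$\CC[\Delta]$ is Cohen--Macaulay. The map $(z_{v})\mapsto(|z_{v}|)$
retracts $\Lk(X)$ onto a copy of $\Delta$. So $\pi_{1}(\Delta)$ is
finite, and hence trivial by the first part of (\ref{case:SR}). By
Reisner's criterion, the reduced rational homology of $\Delta$
vanishes below the top degree. Being simply connected, $\Delta$ is
orientable, and so it is a rational homology sphere. This finishes the
proof of Theorem~\ref{theorem:main}.

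\begin{proof}[Proof of Corollary~\ref{corollary:CY}]
The class $K_{S}$ is torsion, so $C(S,L)$ is log canonical (see
\cite[Section 3.1]{Kollar-book}). Its standard resolution retracts
onto $S$. Hence $S$ is simply connected by
Theorem~\ref{theorem:main}, and then $K_{S}\sim 0$. The cone is
Cohen--Macaulay by Lemma~\ref{lemma:finite}, which gives
$H^{i}(S,\OO_{S})=0$ for $0<i<\dim S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:Enriques}]
Let $\XX$ be a deformation of $X$. It is normal near $x$, because $X$
is normal. Suppose that $\XX^{\circ}$ is Gorenstein. By the theorem of
\cite{Bhatt-de-Jong} quoted in Lemma~\ref{lemma:finite}, the square of
$\omega_{\XX^{\circ}}$ is trivial. So $\omega_{\XX^{\circ}}$ defines
an \'etale double cover of $\XX^{\circ}$. Its restriction is the
double cover defined by $\omega_{X^{\circ}}$, which is unique because
the units of the henselian local ring of $X$ are squares. This cover
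is the punctured cone over the $\mathrm{K3}$ cover of $S$. Thus the
free cover from Lemma~\ref{lemma:cover-cone} extends to $\XX$,
contrary to Proposition~\ref{proposition:key}. Hence the
non-Gorenstein locus of $\XX$ contains a curve through $x$. This curve
is not contained in $X$, since $X\setminus\{x\}$ is smooth, and so it
meets the nearby fibres.

The second assertion is a bordism obstruction of the kind studied in
\cite{BCS}. Here $n=\dim S+1$ is odd and at least $3$. The link
$\Sigma$ bounds the disc bundle $D$ in the dual of $L$. Its contact
distribution $\xi$ is isomorphic to the pullback of $T_{S}$. Suppose
that $M$ is a Stein filling. Both $M$ and $D$ induce on $\Sigma$ the
stably complex structure given by $\xi$. So $Z:=M\cup_{\Sigma}(-D)$ is
a closed stably complex manifold, and its Todd genus is an integer.

The manifold $M$ has the homotopy type of a complex of dimension
$\leqslant n$. Hence $H^{2}(M,\Sigma;\QQ)\simeq H_{2n-2}(M;\QQ)=0$,
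and $H^{2}(M;\QQ)$ injects into $H^{2}(\Sigma;\QQ)$. Since
$c_{1}(\xi)$ is torsion, $c_{1}(Z)$ vanishes in $H^{2}(M;\QQ)$. It is
therefore a rational multiple of the Thom class $u$ of $S\subset D$.
Both classes restrict to $-c_{1}(L)$ on $S$, so $c_{1}(Z)=u$.

Now $\mathrm{td}(Z)=e^{u/2}\hat{A}(Z)$, and only odd powers of $u$
contribute in the top degree, since $n$ is odd. Also
$\hat{A}(Z)|_{S}=\hat{A}(S)\cdot\frac{u/2}{\sinh(u/2)}$. It follows
that
$$
\int_{Z}\mathrm{td}(Z)=\int_{Z}\sinh(u/2)\,\hat{A}(Z)
=\pm\frac{1}{2}\int_{S}\hat{A}(S)=\pm\frac{1}{2}\chi(\OO_{S}).
$$
This is not an integer, a contradiction.
\end{proof}

\begin{remark}
\label{remark:examples}
Here are the examples announced in Remark~\ref{remark:limits}. Let $V$
be a projective manifold, let $L$ be very ample, and let $S\in|L|$ be
smooth. Assume that $H^{1}(V,mL)=0$ for all $m\geqslant -1$. Then the
equation of $S$ is a function on $C(V,L)$ which defines a smoothing of
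$C(S,L|_{S})$.

For $(V,L)=(\mathbb{P}^{3},\OO(4))$ we get a smoothable log canonical
singularity whose link has fundamental group $\mathbb{Z}/4$.

Next take $V=F\times\mathbb{P}^{1}$ and $L=L_{F}\boxtimes\OO(1)$,
where $F$ is an Enriques surface and $L_{F}$ is very ample. By the
K\"unneth formula, $H^{i}(V,mL)=0$ for $i>0$ and $m\geqslant -1$.
Hence $H^{i}(S,mL|_{S})=0$ for $i>0$ and $m\geqslant 0$. So
$C(S,L|_{S})$ is a smoothable isolated rational threefold singularity.
Its resolution has fundamental group
$\pi_{1}(S)=\pi_{1}(V)=\mathbb{Z}/2$.
\end{remark}

\end{document}
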